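\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand\abs[1]{\lvert #1\rvert}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{RULE}{Reduction Rule}

\newcommand\cO{\mathcal{O}}
\newcommand\tO{\widetilde{\mathcal{O}}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\swkept{\mathsf{kept}}
\newcommand\swin{\mathsf{in}}
\newcommand\swout{\mathsf{out}}
\newcommand\swshut{\mathsf{shut}}
\newcommand{\BLOC}{\textsc{Block Graph Deletion}}
\newcommand{\FVS}{\textsc{Feedback Vertex Set}}
\newcommand{\YES}{\textsc{Yes}}
\newcommand{\NO}{\textsc{No}}
\newcommand{\collapse}{\mathrm{NP}\subseteq\mathrm{coNP}/\mathrm{poly}}

\begin{document}
\title[Kernels for block graph deletion]{Quadratic and subquadratic kernels for block graph deletion}
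\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \BLOC\ problem asks whether a given graph can be turned into a block graph by deleting at most $k$ vertices. Kim and Kwon gave a kernel with $\cO(k^6)$ vertices, and Agrawal, Kolay, Lokshtanov, and Saurabh improved the bound to $\cO(k^4)$. We obtain a kernel with $\cO(k^2)$ vertices that does not increase the parameter and can be encoded in $\cO(k^2\log k)$ bits. The exponent in the number of bits is optimal unless $\collapse$. We also prove that, if the parameter is allowed to grow, there is a deterministic kernel with $k^{5/3}\log^{\cO(1)}k$ vertices. The same subquadratic bound follows for \FVS.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

A \emph{kernel} for a parameterized problem is a polynomial-time algorithm that maps each instance $(x,k)$ to an equivalent instance $(x',k')$ of the same problem, with $\abs{x'}+k'$ bounded by a function of $k$. If the output may belong to another problem, we speak of a \emph{compression}. For graph problems one measures the output in bits or in vertices, and the two measures can behave differently. For example, \textsc{Vertex Cover} has a kernel with $\cO(k)$ vertices, while Dell and van Melkebeek~\cite{DvM} proved that it has no compression to $\cO(k^{2-\varepsilon})$ bits for any $\varepsilon>0$, unless $\collapse$.

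The \FVS\ problem asks for at most $k$ vertices whose deletion leaves a forest. Thomass\'e~\cite{Thomasse} gave a kernel with $4k^2$ vertices, and Iwata~\cite{Iwata} lowered this to $2k^2+k$. These kernels have $\cO(k^2)$ edges, so their size in bits has the optimal exponent~\cite{DvM}. To our knowledge, no kernel with $\cO(k^{2-\varepsilon})$ vertices was known. Such bounds are known for some problems with finitely many obstructions, including \textsc{Cluster Vertex Deletion}~\cite{FLLSTZ} and, very recently, \textsc{$d$-Hitting Set}~\cite{SX}.

Polynomial kernels also exist for deletion to several dense classes that generalize forests, such as chordal graphs~\cite{JP}, distance-hereditary graphs~\cite{KKdh}, and Ptolemaic graphs (see~\cite{Tsur}). All three classes contain the \emph{block graphs}, the graphs whose blocks are cliques. This paper concerns the corresponding deletion problem.

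\smallskip
\noindent
\fbox{\parbox{0.96\textwidth}{
\BLOC\\
\textbf{Input:} A graph $G$ and an integer $k$.\\
\textbf{Parameter:} $k$.\\
\textbf{Question:} Can we delete at most $k$ vertices from $G$ so that a block graph remains?}}
\smallskip

Kim and Kwon~\cite{KK} gave a kernel with $\cO(k^6)$ vertices. Agrawal, Kolay, Lokshtanov, and Saurabh~\cite{AKLS} found a $4$-approximation algorithm and obtained a kernel with $\cO(k^4)$ vertices, which is the best previous bound that we know of. We prove three theorems. Here $\tO$ hides factors polynomial in $\log k$, and all algorithms are deterministic.

\begin{THM}\label{thm:main1}
\BLOC\ has a kernel with $\cO(k^2)$ vertices that does not increase the parameter. Its output can be encoded in $\cO(k^2\log k)$ bits.
\end{THM}

This kernel may contain large cliques, so the encoding is not a list of edges. The next theorem gives the optimal exponent for the usual encoding as well. Its lower bound is an immediate consequence of~\cite{DvM}.

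\begin{THM}\label{thm:main2}
\BLOC\ has a kernel with $\tO(k^2)$ vertices and edges. Unless $\collapse$, it has no compression to $\cO(k^{2-\varepsilon})$ bits for any $\varepsilon>0$.
\end{THM}

The lower bound does not extend to the number of vertices.

\begin{THM}\label{thm:main3}
\BLOC\ has a kernel with $\tO(k^{5/3})$ vertices.
\end{THM}

For Theorem~\ref{thm:main1} we follow the strategy of Thomass\'e, as adapted to block graphs in~\cite{KK,AKLS}. We take an approximate solution $S$, and use the expansion lemma until the neighborhood of each vertex of $S$ is covered by $\cO(k)$ cliques. The gain comes from the counting. Instead of bounding the number of blocks and the size of a block separately, we charge every vertex to one of these $\cO(k^2)$ cliques. For this, a class of twins is compared with its own neighborhood rather than with $k$. Guo~\cite{Guo} used a comparison of this kind for \textsc{Cluster Editing}.

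For Theorem~\ref{thm:main3} we re-encode the instance. The idea of passing through a formula with few variables, at the price of a larger parameter, is due in this context to Sheng and Xiao~\cite{SX}. Their encoding for \textsc{$d$-Hitting Set} can use any number of clauses of width $d\ge3$. In a graph, only clauses of width two come without new vertices, and our obstructions have unbounded size, so a different encoding is needed. We store the kernel of Theorem~\ref{thm:main1} in $\cO(k^2/t)$ pages of size $\tO(t)$. We show that a solution can be checked by reading $\cO(kt)$ pages, and that clauses of width two can guarantee that the other pages are irrelevant. This takes $\tO(k^2/t+kt^2)$ variables, and we choose $t$ close to $k^{1/3}$. The proof also gives the following.

\begin{COR}\label{cor:fvs}
\FVS\ has a kernel with $\tO(k^{5/3})$ vertices.
\end{COR}

In Theorems~\ref{thm:main2} and~\ref{thm:main3} and in Corollary~\ref{cor:fvs}, the new parameter can be of the same order as the number of vertices. We do not know whether a subquadratic number of vertices is possible without increasing the parameter. We also do not determine the best exponent for the number of vertices. Unless $\collapse$, our results place it between $1$ and $5/3$.

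\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple, and undirected. For $W\subseteq V(G)$, we write $N(W)$ for the set of vertices outside $W$ with a neighbor in $W$. A \emph{block} is a maximal connected subgraph that has no cut vertex, so bridges and isolated vertices are blocks. We identify blocks and components with their vertex sets. \emph{True twins} are vertices with the same closed neighborhood. A \emph{diamond} is $K_4$ minus an edge, and an \emph{obstruction} is an induced diamond or an induced cycle of length at least $4$. Obstructions are $2$-connected. We assume $k\ge2$, as the other cases can be solved in polynomial time.

The \emph{incidence graph} of a family $\cQ$ of subsets of $V(H)$ is the bipartite graph on $V(H)\cup\cQ$ that joins each set to its elements. We use the following standard characterizations.

\begin{LEM}\label{lem:char}
The following are equivalent for a graph $H$.
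\begin{enumerate}
\item $H$ is a block graph.
\item $H$ has no obstruction.
\item The vertex set of every cycle of $H$ is a clique.
\item The edges of $H$ are covered by a family of cliques whose incidence graph is a forest.
\end{enumerate}
In \textup{(4)}, one can take the family of all blocks.
\end{LEM}

Thus block graphs are closed under taking induced subgraphs, disjoint unions, and gluing at a single vertex. In a block graph, a clique with at least two vertices lies in exactly one block.

For a block graph $F$, let $T_F$ be the incidence forest of its blocks. We refer to the vertices of $T_F$ as \emph{nodes}. For a node $a$, let $V(a)=\{a\}$ if $a$ is a vertex of $F$, and $V(a)=a$ if $a$ is a block. The sets $V(a)$ are the \emph{feet} of $F$. The restriction of a foot to an induced subgraph is empty or a foot of that subgraph.

\begin{LEM}\label{lem:foot}
Suppose that $H-v$ is a connected block graph and $N(v)\neq\emptyset$. Then $H$ is a block graph if and only if $N(v)$ is a foot of $H-v$.
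\end{LEM}
\begin{proof}
Let $H$ be a block graph and let $\abs{N(v)}\ge2$. Any two neighbors of $v$ lie on a common cycle, so $N(v)$ is a clique and lies in a block $B$ of $H-v$. Then $B\cup\{v\}$ is the vertex set of a cycle, so $N(v)=B$. The converse follows from Lemma~\ref{lem:char}(4).
\end{proof}

The first kernel uses three known results.

\begin{THM}[Agrawal et al.~\cite{AKLS}]\label{thm:approx}
Given $(G,k)$, in polynomial time we can either conclude that it is a \NO-instance, or find a set $S$ of at most $4k$ vertices such that $G-S$ is a block graph.
\end{THM}

\begin{PROP}[Kim and Kwon~\cite{KK}]\label{prop:flower}
Let $H-v$ be a block graph. In polynomial time we can find either $k+1$ obstructions of $H$ that pairwise intersect exactly in $v$, or a set of at most $7k$ vertices of $H-v$ whose deletion from $H$ leaves a block graph.
\end{PROP}

This is a special case of \cite[Proposition~3.1]{KK}. Here every obstruction contains $v$, and the set constructed there avoids $v$.

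\begin{THM}[Expansion lemma~\cite{Thomasse}]\label{thm:expansion}
Consider a bipartite graph with nonempty sides $Y$ and $\cC$, where $\abs{\cC}\ge2\abs{Y}$ and no element of $\cC$ is isolated. In polynomial time we can find nonempty sets $Y'\subseteq Y$ and $\cC'\subseteq\cC$ with $N(\cC')\subseteq Y'$, and assign to each $w\in Y'$ two of its neighbors in $\cC'$ so that no element is assigned twice.
\end{THM}

\section{Reduction rules}\label{sec:rules}

An \emph{annotated instance} $(G,D,\ell)$ consists of a graph $G$, a set $D$ of two-element subsets of $V(G)$ called \emph{pairs}, and an integer $\ell$. A \emph{solution} is a set $X$ of at most $\ell$ vertices that meets every pair and such that $G-X$ is a block graph. The pairs play the role of the double edges in~\cite{Thomasse}; see also~\cite{JP,Tsur}. Let $G^D$ be obtained from $G$ by adding, for each pair, two new vertices whose neighborhood is that pair. This gadget also appears in~\cite{KK}.

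\begin{LEM}\label{lem:pairs}
An annotated instance $(G,D,\ell)$ has a solution if and only if $(G^D,\ell)$ is a \YES-instance. The same holds with forests in place of block graphs.
\end{LEM}
\begin{proof}
After the deletion of a solution, the new vertices have degree at most $1$. Conversely, a deletion set of $G^D$ meets the obstruction formed by each pair and its two new vertices. Replacing each deleted new vertex by a vertex of its pair gives a solution.
\end{proof}

We apply Theorem~\ref{thm:approx} to the input and start with $D=\emptyset$ and $\ell=k$. The letter $k$ always denotes the original parameter. Throughout the reduction, $\ell\le k$, $\abs{S}\le4k$, the graph $F:=G-S$ is a block graph, and every pair meets $S$. A deleted vertex is also removed from $S$. If $\ell$ becomes negative, we answer \NO. We always apply the first applicable rule.

\subsection{Basic reduction rules}
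The first four rules are variants of rules in~\cite{KK}.

\begin{RULE}[Irrelevant vertex rule]\label{rule:irrelevant}
Delete a vertex that lies in no obstruction and in no pair.
\end{RULE}

\begin{RULE}[Local twin rule]\label{rule:twin}
Let $W\subseteq V(F)$ be a set of pairwise true twins of $G$ that meets no pair. If $\abs{W}\ge\abs{N(W)}+2$, delete one vertex of $W$.
\end{RULE}

\begin{RULE}[Path rule]\label{rule:path}
Let $x_0x_1x_2x_3x_4$ be an induced path of $F$ such that $x_1,x_2,x_3$ have degree $2$ in $G$ and lie in no pair. Delete $x_2$ and add the edge $x_1x_3$.
\end{RULE}

\begin{RULE}[Forced vertex rule]\label{rule:forced}
Let $v\in S$. Suppose that $v$ lies in more than $k$ pairs, or that Proposition~\ref{prop:flower} applied to $G[V(F)\cup\{v\}]$ returns $k+1$ obstructions. Delete $v$ and the pairs containing it, and decrease $\ell$ by one.
\end{RULE}

\begin{LEM}\label{lem:basic}
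Reduction Rules~\ref{rule:irrelevant}--\ref{rule:forced} are safe and can be applied in polynomial time.
\end{LEM}
\begin{proof}
Rules~\ref{rule:irrelevant} and~\ref{rule:forced} are clearly safe.

For Rule~\ref{rule:twin}, let $w$ be the deleted vertex. A solution for $G$ restricts to one for $G-w$. Let $X$ be a solution for $G-w$. An obstruction contains at most two vertices of $W$. Hence, if two vertices of $W\setminus\{w\}$ are outside $X$, then in any obstruction of $G-X$ we could replace $w$ by an unused twin, and so $X$ is a solution for $G$. Otherwise $\abs{X\cap W}\ge\abs{W}-2\ge\abs{N(W)}$. Then $(X\setminus W)\cup N(W)$ is a solution for $G$, as its deletion leaves the disjoint union of the clique $W$ and an induced subgraph of $G-w-X$.

For Rule~\ref{rule:path}, we may restrict attention to sets $X$ avoiding $x_2$, because $x_2$ can be replaced by $x_1$. The cycles avoiding $X$ before and after the change correspond to each other. In both graphs a cycle through $x_1$ or $x_3$ contains the non-adjacent vertices $x_0$ and $x_3$, and the other cycles are unaffected. By Lemma~\ref{lem:char}(3), the rule is safe and $F$ remains a block graph.

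A vertex $x$ lies on an induced cycle of length at least $4$ exactly when two non-adjacent neighbors of $x$ are joined by a path whose inner vertices avoid $N(x)\cup\{x\}$. So Rule~\ref{rule:irrelevant} can be tested in polynomial time. For Rule~\ref{rule:twin} it suffices to test maximal sets $W$. The other two tests are immediate.
\end{proof}

\subsection{The expansion rule}
Suppose that the basic rules do not apply, and let $v\in S$. Let $S_v$ consist of the set returned by Proposition~\ref{prop:flower} and the vertices of $F$ paired with $v$. Then $\abs{S_v}\le8k$, and $Y:=(S\setminus\{v\})\cup S_v$ has at most $12k$ vertices. Let $\cC_v$ be the set of components of $F-S_v$ that contain a neighbor of $v$. For $C\in\cC_v$, the graph $G[C\cup\{v\}]$ is a block graph.

We \emph{link} $C\in\cC_v$ to $w\in Y$ if some vertex of $C$ is adjacent to $w$ or paired with $w$. Every pair meeting $C$ has its other vertex in $S\setminus\{v\}\subseteq Y$. So if $C$ had no link, then it would meet no pair and satisfy $N(C)=\{v\}$, and Rule~\ref{rule:irrelevant} would apply. Hence every $C\in\cC_v$ has a link.

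\begin{RULE}[Expansion rule]\label{rule:expansion}
If $\abs{\cC_v}>24k$, apply Theorem~\ref{thm:expansion} to the links to obtain $Y'$ and $\cC'$. Delete all edges between $v$ and $\bigcup\cC'$, and add the pair $\{v,w\}$ for every $w\in Y'$.
\end{RULE}

\begin{LEM}\label{lem:expansion}
Reduction Rule~\ref{rule:expansion} is safe.
\end{LEM}
\begin{proof}
Let $G'$ be the new graph and let $W=\bigcup\cC'$. A set containing $v$ solves both instances or neither. So let $X$ be a set avoiding $v$.

If $X$ solves the new instance, then $Y'\subseteq X$. Thus $G-X$ is obtained from $G'-X-W$ by gluing the block graphs $G[(C\setminus X)\cup\{v\}]$, $C\in\cC'$, at $v$. Hence $X$ solves the old instance.

Now let $X$ solve the old instance. Let $w\in Y'\setminus X$, and let $C_1,C_2$ be assigned to $w$. If $X$ misses $C_1\cup C_2$, then both links come from edges. Then $G-X$ has a cycle through $v,C_1,w,C_2$, and its vertex set is not a clique, a contradiction. Therefore $\abs{X\cap W}\ge\abs{Y'\setminus X}$, and $X':=(X\setminus W)\cup Y'$ has size at most $\ell$. Every new pair and every pair meeting $W$ meets $Y'$, so $X'$ meets all pairs. Finally, $G'-X'$ is the disjoint union of $F[W]$ and an induced subgraph of $G-X$.
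\end{proof}

Every rule decreases $\abs{V(G)}+\abs{E(G)}$. So in polynomial time we answer \NO\ or reach a \emph{reduced instance}, to which no rule applies.

\section{Bounding the size of a reduced instance}\label{sec:count}

Consider a reduced instance and let $v\in S$. By Lemma~\ref{lem:foot}, for each $C\in\cC_v$ the set $N(v)\cap C$ is either a single vertex, or has at least two vertices and equals $B\setminus S_v$ for a block $B$ of $F$. Let $\cB_v$ be the set of these blocks, and let $A_v$ consist of $S_v$ and these single vertices. Then $\abs{A_v}+\abs{\cB_v}\le32k$ and
\begin{equation}\label{eq:describe}
N(v)\setminus(S\cup A_v)=\Bigl(\bigcup\cB_v\Bigr)\setminus A_v.
\end{equation}

\begin{LEM}\label{lem:count}
A reduced instance has $\cO(k^2)$ vertices.
\end{LEM}
\begin{proof}
Let $M=\sum_{v\in S}(\abs{A_v}+\abs{\cB_v})\le128k^2$. Mark the nodes of $T_F$ that belong to some $A_v$ or $\cB_v$. An unmarked vertex of $F$ lies in no pair. If all its blocks are unmarked too, then it has no neighbor in $S$, by~\eqref{eq:describe}. Let $T'$ be the union of all paths of $T_F$, possibly trivial, whose ends are marked.

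We claim that every vertex $x$ of $F$ is at distance at most $1$ from $T'$ in $T_F$. Suppose not. If the tree containing $x$ misses $T'$, let $C$ be the set of vertices of $F$ in that tree. Otherwise, let $y\ne x$ be the last vertex of $F$ on the shortest path from $x$ to $T'$, and let $C$ be the set of vertices of $F$ in the tree of $T_F-y$ containing $x$. In both cases the vertices of $C$ and all their blocks are unmarked. So $C$ meets no pair, and $N(C)$ is empty or equals $\{y\}$. An obstruction meeting $C$ would lie in $C\cup N(C)\subseteq V(F)$, which is impossible. Thus Rule~\ref{rule:irrelevant} applies, a contradiction.

It follows that every block with at least two vertices is a node of $T'$, since otherwise one of its vertices would be at distance at least $2$ from $T'$. Hence each vertex of $F$ outside $T'$ lies in exactly one block, and that block is in $T'$. For a block $B$ in $T'$, let $W_B=B\setminus V(T')$. By~\eqref{eq:describe}, each vertex of $W_B$ has closed neighborhood $B\cup\{v\in S:B\in\cB_v\}$. Since Rule~\ref{rule:twin} does not apply,
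\[
\abs{W_B}\le1+\deg_{T'}(B)+\abs{\{v\in S:B\in\cB_v\}}.
\]
Summing over $B$ gives $\abs{V(F)}\le3\abs{V(T')}+M$.

It remains to bound $T'$. Its nodes of degree at most $1$ are marked. So at most $2M$ nodes are marked or have degree at least $3$ in $T'$, and deleting them leaves at most $2M$ paths. Suppose that one of these paths has ten or more nodes. Then it has a subpath $x_0,B_1,x_1,\ldots,B_4,x_4$ in which the $B_i$ are blocks. Among the vertices of $B_1\cup\dots\cup B_4$, only $x_0$ and $x_4$ can have a neighbor in $S$.

A vertex of $W_{B_i}$ has the clique $B_i$ as its closed neighborhood. An obstruction containing it must therefore be a diamond in which a vertex outside $B_i$ has two neighbors in $B_i$. There is no such vertex in $F$, and none in $S$. So $W_{B_i}=\emptyset$ by Rule~\ref{rule:irrelevant}, and $B_i=\{x_{i-1},x_i\}$ for each $i$. Now Rule~\ref{rule:path} applies, a contradiction. We conclude that $\abs{V(T')}\le20M$ and $\abs{V(G)}\le61M+4k$.
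\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
We compute a reduced instance and output $(G^D,\ell)$. It is equivalent to the input by Lemmas~\ref{lem:pairs}, \ref{lem:basic}, and~\ref{lem:expansion}. Each vertex of $S$ lies in at most $k$ pairs, so there are at most $8k^2$ new vertices. By Lemma~\ref{lem:count}, $G^D$ has $\cO(k^2)$ vertices.

A new vertex has at most one neighbor outside $S$. Hence $G^D-S$ is a block graph, and the members of $\cB_v$ are still blocks of it. After we add the at most $2k$ new neighbors of $v$ to $A_v$, equation~\eqref{eq:describe} holds in $G^D$, and $\abs{A_v}+\abs{\cB_v}\le34k$. So $G^D$ is determined by the adjacency matrix on $S$, the incidence forest of $G^D-S$, and the sets $A_v$, $A_v\cap N(v)$, and $\cB_v$ for $v\in S$. These take $\cO(k^2\log k)$ bits.
\end{proof}

\section{Verifiers with free clauses}\label{sec:verifiers}

A \emph{system} consists of a Boolean circuit of fan-in two and a set of \emph{free clauses}, each a disjunction of two literals of distinct inputs of the circuit. It is \emph{satisfiable} if some assignment satisfies the circuit and all free clauses. Its \emph{size} is the number of inputs and gates. The free clauses are not counted, for the following reason.

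\begin{LEM}\label{lem:back}
Given a system of size $n$ with $m$ free clauses, we can construct in polynomial time an instance of \BLOC\ with $\cO(n)$ vertices and $\cO(n+m)$ edges that is a \YES-instance if and only if the system is satisfiable. The same holds for \FVS.
\end{LEM}
\begin{proof}
Introduce a variable for each gate, and express the circuit by $\cO(n)$ clauses of width at most three. Build a graph $J$ as in the usual reduction to \textsc{Independent Set}. For each variable, take a clique on its two literals. For each clause of the circuit, take a clique with one vertex per literal, and join this vertex to the opposite literal. For each free clause $\lambda\vee\mu$, join $\neg\lambda$ to $\neg\mu$. The chosen cliques partition $V(J)$; let $c$ be their number. The system is satisfiable if and only if $J$ has an independent set meeting all $c$ cliques.

Attach a pendant vertex $x'$ to each $x\in V(J)$, and then add a vertex $u$ adjacent to all vertices. Let $D$ consist of the two-element subsets of the $c$ cliques, and let $\ell=\abs{V(J)}-c$. A set of size at most $\ell$ meets all pairs exactly when it consists of all but one vertex of each clique. If two remaining vertices $x,y$ of $J$ are adjacent, then $\{u,x,x',y\}$ induces a diamond. Otherwise the remaining graph consists of edges and triangles glued at $u$. Now apply Lemma~\ref{lem:pairs}. For \FVS\ we omit the vertices $x'$. The remaining graph then contains a triangle in the first case and is a star in the second.
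\end{proof}

We describe circuits by programs, using the quasilinear form of the Cook--Levin theorem.

\begin{THM}[\cite{GS,PF,Robson}]\label{thm:ram}
Fix a nondeterministic random access machine with logarithmic cost. Given $n\le\tau$, one can construct in time polynomial in $\tau$ a circuit of size $\tau\log^{\cO(1)}\tau$ such that a string in $\{0,1\}^n$ is accepted within time $\tau$ if and only if it extends to a satisfying assignment of the circuit.
\end{THM}

A \emph{verifier} is such a machine whose input has two parts. The \emph{hard-wired data} are fixed by the kernelization algorithm. The other input bits are called \emph{switches}, and the kernelization algorithm may impose free clauses on them. We only consider runs in which the switches satisfy the free clauses. The \emph{cost} of a verifier is a bound on its input length and running time. By Theorem~\ref{thm:ram}, a verifier of cost $\tau$ yields a system of size $\tau\log^{\cO(1)}\tau$ that is satisfiable exactly when some run accepts.

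Free clauses allow a verifier to read from a table that is too large to be hard-wired. We distribute the table by an expanding graph, as in the batch codes of Ishai, Kushilevitz, Ostrovsky, and Sahai~\cite{IKOS}. The graph comes from the following explicit dispersers.

\begin{THM}[Ta-Shma, Umans, and Zuckerman~\cite{TUZ}]\label{thm:disperser}
There is a constant $c$ with the following property. Given $P\ge4$ and a power of two $s\le P$, one can construct in time polynomial in $P$ a bipartite graph with $P$ left vertices of degree at most $\log^cP$ and with $M\ge s/\log^cP$ right vertices, in which every set of $s$ left vertices has at least $M/2$ neighbors.
\end{THM}

\begin{LEM}\label{lem:pages}
Let a table consist of $P$ pages of $L$ bits each, and let $q\ge1$, where $P,L,q\le k^{\cO(1)}$. At cost $\tO(P+qL)$, a verifier can choose any set of at most $q$ pages, called \emph{open}, and obtain their contents. In every accepting run, at most $q$ pages are open and the contents obtained are correct.
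\end{LEM}
\begin{proof}
We may assume that $P\ge4$ and $q\le P$. For each power of two $s\le q$, take the graph of Theorem~\ref{thm:disperser} with the pages on the left. Note that $M\le2s\log^cP$. Replace each right vertex by $\lceil4s/M\rceil$ copies, so that every $s$ pages have at least $2s$ neighbors. Take the union of these graphs with disjoint right sides, and call its right vertices \emph{slots}. There are $\tO(q)$ slots and $\tO(P)$ edges. By Hall's theorem, any set of at most $q$ pages can be matched into the slots.

Give each slot $L$ switches, and each edge one switch. For each edge, add $L$ free clauses saying that if its switch is on, then the switches of its slot spell its page. The verifier guesses at most $q$ pages. For each of them, it finds an incident edge whose switch is on and reads the slot, rejecting if there is no such edge. What it reads is correct. For any choice of at most $q$ pages, a matching gives a suitable setting of the switches.
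\end{proof}

\section{Verifying a solution}\label{sec:verifying}

From now on, $(G,\ell)$ is the output of Theorem~\ref{thm:main1}, with the sets $S$, $A_v$, and $\cB_v$ from its proof.

\subsection{Records}
Let $F$ be any induced subgraph of $G-S$. Root each tree of $T_F$ at a block. Every block then has a child, and every vertex of $F$ is a child of exactly one block. Number the vertices of $F$ so that the children of each block form an interval. A block consists of this interval and at most one more vertex. A \emph{run} of $v\in S$ in $F$ is a maximal interval of neighbors of $v$ that are children of the same block.

\begin{LEM}\label{lem:runs}
Each $v\in S$ has at most $68k$ runs in $F$, and $G[N(v)\cap V(F)]$ has at most $34k$ components.
\end{LEM}
\begin{proof}
Each member of $\cB_v$ restricts to a block of $F$ or to at most one vertex. By~\eqref{eq:describe}, $N(v)\cap V(F)$ is therefore obtained from the children of at most $\abs{\cB_v}$ blocks by adding or removing at most $\abs{A_v}+\abs{\cB_v}$ vertices. Each such change creates at most one more run. The second bound holds because $N(v)\cap V(F)$ is covered by $\abs{A_v}+\abs{\cB_v}$ cliques.
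\end{proof}

Now fix a set $R$ with $S\subseteq R\subseteq V(G)$, and put $F=G-R$ and $T=T_F$. We describe the edges between $R$ and $F$ by \emph{records}. A record $r$ has an \emph{owner} $v_r\in R$, a \emph{position} $a_r\in V(T)$, and a nonempty set $N_r\subseteq V(a_r)$. Each $v\in R$ is described in one of two ways.
\begin{itemize}
\item By \emph{run records}, if $v\in S$. There is one record for each run $N_r$ of $v$, positioned at the common parent of its vertices.
\item By \emph{foot records}, if every component of $G[N(v)\cap V(F)]$ is a foot of $F$. There is one record for each component $N_r$, and $V(a_r)=N_r$.
\end{itemize}
In both cases the sets $N_r$ owned by $v$ partition $N(v)\cap V(F)$.

We also label the nodes by the standard heavy path method. At each non-leaf node of $T$, select the edge to a child with a largest subtree. A path from a root has $\cO(\log k)$ unselected edges. The \emph{address} of a node consists of its preorder number, the size of its subtree, its root, and the unselected edges on its path from the root. A record is stored as its owner, the address of $a_r$, and the sets $N_r$ and $V(a_r)$, each given by at most two intervals. This takes $\tO(1)$ bits.

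Let $X$ be a set of at most $\ell$ vertices, and let $I=R\setminus X$. A record is \emph{active} if $v_r\in I$, and \emph{live} if moreover $N_r\not\subseteq X$. Given a list of distinct records, let $U$ be the union of those components of $F-X$ that meet $N_r$ for some live record $r$ in the list. The list is \emph{closed} if it contains every live record $r$ with $N_r\cap U\ne\emptyset$.

\begin{LEM}\label{lem:feet}
Suppose that a verifier has $X$, the addresses of the vertices of $X\cap V(F)$, and a closed list of $m$ records. In time $\tO(m+k)$ it can verify that every nonempty set $N(v)\cap K$, with $v\in I$ and $K$ a component of $G[U]$, is a foot of $G[U]$. In that case it obtains all triples $(v,K,N(v)\cap K)$, with components and feet represented by unique names of $\cO(\log k)$ bits.
\end{LEM}
\begin{proof}
After sorting $X$, we can count the vertices outside $X$ in any interval by binary search. In particular, we can discard the records that are not live.

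Two vertices of $F-X$ lie in the same component exactly when they lie in the same tree of $T-X$. For a live record $r$, the tree containing $a_r$ contains $N_r\setminus X$. One sweep in preorder finds the nearest ancestor $x\in X$ of each position $a_r$. If there is none, the tree is named by the root. Otherwise it is named by $x$ and the edge leaving $x$ towards $a_r$. This edge appears in the address of $a_r$, unless it is the selected edge at $x$, which we denote by a special symbol.

Sort the records into groups by their owner $v$ and component $K$. As the list is closed, the sets $N_r\setminus X$ in a group partition $N(v)\cap K$. If there is just one vertex in total, we find it by binary search, and it names the foot.

Otherwise $N(v)\cap K$ is a foot exactly when it equals $B\setminus X$ for a block $B$ of $F$, which is then unique. Such a block is the position of a record in the group. For run records, this is because $B\setminus X$ contains a child of $B$. For foot records, the clique $B\setminus X$ lies in a single set $N_r$, which must be $B$. So we guess that record, and check by counting that each $N_r\setminus X$ lies in $B$ and that the sizes add up to $\abs{B\setminus X}$. The foot is named by $B$.
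\end{proof}

\subsection{Certificates}
The triples of Lemma~\ref{lem:feet} contain all that we need to know about $G[U]$.

\begin{LEM}\label{lem:certificate}
Let $H$ be a graph whose vertex set is partitioned into $I$ and $U$, where $H[U]$ is a block graph. Then $H$ is a block graph if and only if there is a family $\cQ$ of vertex sets, each meeting $I$, with the following properties.
\begin{enumerate}[\rm({C}1)]
\item Each nonempty set $Q\cap U$ with $Q\in\cQ$ is a foot of $H[U]$, and no foot of size at least two arises from two members.
\item The pairs $(v,Q\cap U)$ with $Q\in\cQ$, $v\in Q\cap I$, and $Q\cap U\ne\emptyset$ are exactly the pairs $(v,N(v)\cap K)$ with $v\in I$, $K$ a component of $H[U]$, and $N(v)\cap K\ne\emptyset$.
\item Let $\Phi$ be the graph on $I$, $\cQ$, and the components of $H[U]$ that joins each $Q\in\cQ$ to the vertices of $Q\cap I$ and to the component that it meets, if any. Then $\Phi$ is a forest.
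\item Every edge of $H[I]$ lies in a member of $\cQ$.
\item For each $Q\in\cQ$, the set $Q\cap I$ is a clique.
\end{enumerate}
If $H$ is a block graph, one can take the blocks of $H$ that meet $I$.
\end{LEM}
\begin{proof}
Suppose that $\cQ$ satisfies (C1). Let $\cQ^+$ consist of $\cQ$ and the blocks of $H[U]$, omitting the blocks of size at least two that have the form $Q\cap U$. Form a graph $\Psi$ from $T_{H[U]}$ by adding the nodes $I\cup\cQ$ and joining each $Q$ to the vertices of $Q\cap I$. If $Q\cap U$ is a single vertex, also join $Q$ to this vertex, and if it is larger, join $Q$ to this block.

Contracting the trees of $T_{H[U]}$ in $\Psi$ gives $\Phi$. Contracting instead the edges between $\cQ$ and the blocks, which form a matching, gives the incidence graph of $\cQ^+$. Neither operation creates loops or parallel edges. Hence $\Phi$ is a forest if and only if the incidence graph of $\cQ^+$ is a forest.

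If (C1)--(C5) hold, then $\cQ^+$ is a family of cliques covering all edges. So $H$ is a block graph by Lemma~\ref{lem:char}.

Conversely, let $H$ be a block graph and let $\cQ$ consist of its blocks meeting $I$. Conditions (C1), (C4), and (C5) are clear. The family $\cQ^+$ consists of the blocks of $H$ and possibly some singletons, which gives (C3). If $N(v)\cap K\ne\emptyset$, then this set together with $v$ is a clique by Lemma~\ref{lem:foot}, and lies in a unique block. Any block $Q$ that contains $v$ and meets $K$ shares an edge with this clique, so it is that block. Since also $Q\cap U\subseteq N(v)\cap K$, equality holds. This gives (C2).
\end{proof}

We apply the lemma to $H=G[I\cup U]$. The verifier guesses $\cQ$, giving each member by the list $Q\cap I$ and at most one of the names of feet from Lemma~\ref{lem:feet}. We shall repeatedly use the following observation.
\begin{equation}\label{eq:forest}
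\parbox{0.84\textwidth}{If a forest has a bipartition $(A,A')$ in which every node of $A'$ has degree at least $2$, then it has at most $2\abs{A}$ edges.}
\end{equation}
A block of $H$ meeting $I$ has degree at least $2$ in $\Phi$, unless it is an isolated vertex. So a guess of length $\tO(\abs{R}+m)$ suffices. Conditions (C1)--(C3) can be checked in time $\tO(\abs{R}+m)$ by sorting and graph search.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Take $R=S$ and use run records for all its vertices. Hard-wire all $\cO(k^2)$ records, the addresses of all vertices of $F$, and the adjacency matrix of $G[S]$. The verifier guesses $X$. The list of all records is closed, and the components of $F-X$ outside $U$ have no neighbor in $I$. So $G-X$ is a block graph if and only if $H$ is. This is verified by Lemmas~\ref{lem:feet} and~\ref{lem:certificate}; note that if $H$ is a block graph, then the test of Lemma~\ref{lem:feet} can be passed by Lemma~\ref{lem:foot}. By (C3), two members of $\cQ$ share at most one vertex of $I$, so (C4) and (C5) can be checked in time $\tO(k^2)$. The verifier has cost $\tO(k^2)$ and no free clauses. Lemma~\ref{lem:back} gives the kernel.

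An instance $(J,k)$ of \textsc{Vertex Cover} is equivalent to the annotated instance formed by the edgeless graph on $V(J)$, the pairs $E(J)$, and $k$. By Lemma~\ref{lem:pairs}, it reduces to \BLOC\ with the same parameter. Thus the lower bound of~\cite{DvM} quoted in the introduction carries over.
\end{proof}

\section{A kernel with a subquadratic number of vertices}\label{sec:subquadratic}

In this section we construct a verifier of cost $\tO(k^{5/3})$. Let $t=\lceil k^{1/3}\rceil$, so that $k^2/t$ and $kt^2$ are both $\cO(k^{5/3})$.

\subsection{Choosing the records}
Greedily find a maximal family of induced diamonds such that each has exactly one vertex in $S$, they are pairwise disjoint outside $S$, and each vertex of $S$ lies in at most $t$ of them. Let $Z$ be the set of their vertices outside $S$. Put $R=S\cup Z$, $F=G-R$, and $T=T_F$. Then $\abs{R}=\cO(kt)$. A vertex of $S$ is \emph{saturated} if it lies in $t$ of the diamonds. All other vertices of $R$ are \emph{unsaturated}.

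\begin{LEM}\label{lem:saturated}
At most $k/t$ saturated vertices lie outside any solution. Every unsaturated vertex can be described by foot records.
\end{LEM}
\begin{proof}
If a solution avoids a saturated vertex, then it meets each of the $t$ diamonds of this vertex in $Z$. The diamonds are disjoint in $Z$, and the first claim follows.

If $v$ is unsaturated, then $G[V(F)\cup\{v\}]$ has no induced diamond. This holds by maximality if $v\in S$, and because $G-S$ is a block graph if $v\in Z$. So $N(v)\cap V(F)$ contains no induced path on three vertices, and its components are cliques. A component with at least two vertices is a whole block of $F$, since a further vertex of that block would be non-adjacent to $v$ and would give a diamond.
\end{proof}

We use run records for saturated vertices and foot records for the others. A vertex of $Z$ owns at most one record for each block of $G-S$ containing it. Together with Lemma~\ref{lem:runs}, this shows that there are $\cO(k^2)$ records. Split the records of each owner into pages of $t$ records, the last page possibly being shorter. There are $\cO(k^2/t+\abs{R})=\cO(k^{5/3})$ pages.

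\subsection{Crowded records}
The \emph{weight} of a node of $T$ is its degree in $T$ plus the number of records positioned at it. A node is \emph{heavy} if its weight exceeds $t$, and \emph{light} otherwise. The total weight is $\cO(k^2)$, so there are $\cO(k^2/t)$ heavy nodes.

Let $X$ be a set of at most $\ell$ vertices. A node $a$ is \emph{dead} if $V(a)\subseteq X$. Each dead block has a child in $X$, so at most $2k$ nodes are dead. Deleting all dead nodes from $T$ leaves one tree $T(K)$ for each component $K$ of $F-X$. Let $T^X$ be the forest obtained from $T$ by deleting only the dead \emph{heavy} nodes. An active record is \emph{crowded} if some tree of $T^X$ contains both its position and the position of another active record.

\begin{LEM}\label{lem:few}
If $X$ is a solution, then $\cO(kt)$ foot records are crowded.
\end{LEM}
\begin{proof}
At most $2kt$ records are positioned at dead light nodes. Any other crowded foot record is positioned in some $T(K)$, and is live. The active foot records positioned in one tree $T(K)$ have distinct owners. Indeed, otherwise an owner has two non-adjacent neighbors in $K$, contrary to Lemma~\ref{lem:foot}.

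Join each $v\in I$ to the components of $F-X$ in which it has a neighbor. The resulting bipartite graph is a forest, because a cycle in it would give a cycle of $G-X$ through two different components of $F-X$. Call $K$ \emph{shared} if it has degree at least $2$ in this forest. By~\eqref{eq:forest}, the shared components account for at most $2\abs{R}$ active foot records.

A component $K$ that is not shared accounts for at most one active foot record $r$. Suppose that $r$ is crowded. At most $2kt$ of the trees $T(K)$ are adjacent in $T$ to a dead light node. If $T(K)$ is not among them, then it is a whole tree of $T^X$, and it contains the position of another active record $r'$. If $r'$ were live, then it would have the same owner as $r$, and would be a second active foot record in $T(K)$. Hence $N_{r'}\subseteq X$, although $a_{r'}$ is not dead. So $r'$ is a run record, and $a_{r'}$ is a block with a child in $X$. There are at most $k$ such blocks.

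Altogether, at most $4kt+2\abs{R}+k$ foot records are crowded.
\end{proof}

Our verifier guesses $X$. It has a switch $\swkept(v)$ for each $v\in R$, and checks that this switch is on exactly when $v\notin X$. The next lemma shows that the free clauses can force it to read every crowded record.

\begin{LEM}\label{lem:list}
At cost $\tO(k^{5/3})$, the verifier can obtain a list of $\cO(kt^2)$ records which, in every accepting run, contains all crowded records and all active run records. If $X$ is a solution, then some setting of the switches passes the tests involved.
\end{LEM}
\begin{proof}
Apply Lemma~\ref{lem:pages} to the pages of records, with $q$ a sufficiently large constant multiple of $kt$. The list consists of the records on the open pages.

Number the records, and let $r[i]$ be the $i$-th bit of the number of $r$. For each heavy node $h$, bit position $i$, and bit $b$, take two switches $\swin(h,i,b)$ and $\swout(h,i,b)$. For each page $p$, take a switch $\swshut(p)$. The sets $V(h)$ of the heavy nodes are hard-wired as pairs of intervals, so the verifier can tell which heavy nodes are dead. It checks that
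\begin{itemize}
\item $\swin(h,i,b)$ implies $\swout(h,i,b)$ whenever $h$ is not dead,
\item $\swshut(p)$ is on exactly when $p$ is not open and its owner is in $I$, and
\item $\swshut(p)$ is off whenever the owner of $p$ is saturated.
\end{itemize}
The cost is $\tO(k^2/t+kt^2)$. The last two tests ensure that all active run records are listed.

A heavy node $h$ is \emph{visible} from a node $a$ if $T$ has a path from $a$ to $h$ whose only heavy node is $h$. We allow $a=h$. We impose the following free clauses for all $i$ and $b$ and all records $r$, where $p_r$ is the page of $r$.
\begin{enumerate}[(a)]
\item $\swkept(v_r)\to\swin(h,i,r[i])$, if $h$ is visible from $a_r$.
\item $\swout(h,i,b)\to\swin(h',i,b)$, if $h\ne h'$ are heavy nodes joined by a path whose inner nodes are light.
\item $\swout(h,i,1-r[i])\to\neg\swshut(p_r)$, if $h$ is visible from $a_r$.
\item $\swkept(v_{r'})\to\neg\swshut(p_r)$, if $r'\ne r$ and a path of light nodes, possibly trivial, joins $a_{r'}$ to $a_r$.
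\end{enumerate}

Suppose that the tests and clauses hold, and let $r$ be crowded. Take an active record $r'\ne r$ and a path from $a_{r'}$ to $a_r$ in $T^X$. If the path has no heavy node, then $\swshut(p_r)$ is off by (d). Otherwise let $h_1,\ldots,h_s$ be its heavy nodes in order. None of them is dead. Choose $i$ with $b:=r'[i]\ne r[i]$. By (a), $\swin(h_1,i,b)$ is on. By the first test and (b), $\swout(h_j,i,b)$ is on for $j=1,\ldots,s$. So $\swshut(p_r)$ is off by (c). In both cases $p_r$ is open, because $v_r\in I$.

Now let $X$ be a solution. Open the pages containing a crowded foot record, and all pages of the saturated vertices outside $X$. By Lemmas~\ref{lem:runs}, \ref{lem:saturated}, and~\ref{lem:few}, their number is at most
\[
\cO(kt)+\frac{k}{t}\Bigl(\frac{68k}{t}+1\Bigr)=\cO(kt).
\]
If $h$ is dead, turn all $\swin(h,i,b)$ on and all $\swout(h,i,b)$ off. If $h$ is not dead, turn both switches on exactly when the tree of $T^X$ containing $h$ contains the position of an active record whose $i$-th bit is $b$. Set $\swshut(p)$ as the second test requires. Then the tests and the clauses (a) and (b) hold. If $\swshut(p_r)$ is on, then $r$ is active and not crowded, so the premises of (c) and (d) are false.
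\end{proof}

\subsection{The edges inside \texorpdfstring{$R$}{R}}
We cannot afford to hard-wire $G[R]$, so (C4) and (C5) also need free clauses.

\begin{LEM}\label{lem:inside}
Suppose that the verifier has a family $\cQ$ satisfying \textup{(C3)} for $H=G[I\cup U]$. There are tests of cost $\tO(k^{5/3})$ that can be passed only if \textup{(C4)} and \textup{(C5)} hold. They can be passed if $H$ is a block graph and $\cQ$ consists of its blocks meeting $I$.
\end{LEM}
\begin{proof}
We start with (C4). Root the trees of $\Phi$ and give its nodes distinct names of $\cO(\log k)$ bits. For $v\in I$, let $\pi(v)$ and $\gamma(v)$ be its parent and its grandparent, each taken to be $v$ if it does not exist. Distinct vertices $u,v\in I$ lie in no common member of $\cQ$ exactly when
\begin{equation}\label{eq:differ}
\pi(u)\ne\pi(v),\qquad\gamma(u)\ne v,\qquad\text{and}\qquad u\ne\gamma(v).
\end{equation}
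For each choice of bit positions $i_1,i_2,i_3$ and bits $b_1,b_2,b_3$, take new switches $\lambda_v$ and $\rho_v$ for all $v\in R$. The verifier checks that $\lambda_u$ is on exactly when $u\in I$ and
\[
(\pi(u)[i_1],\ \gamma(u)[i_2],\ u[i_3])=(b_1,b_2,b_3),
\]
and that $\rho_v$ is on exactly when $v\in I$ and
\[
(\pi(v)[i_1],\ v[i_2],\ \gamma(v)[i_3])=(1-b_1,1-b_2,1-b_3).
\]
For adjacent $u,v\in R$, impose the free clause $\neg\lambda_u\vee\neg\rho_v$. It fails for some choice exactly when $u,v\in I$ and~\eqref{eq:differ} holds. So these clauses express (C4), at cost $\tO(\abs{R})$.

For (C5), we treat three kinds of pairs of vertices in a member $Q$.

\emph{Both vertices in $Z$.} The block graph $G[Z]$ has $\cO(kt)$ vertices, and we hard-wire its blocks. If $\abs{Q\cap Z}\ge2$, the verifier guesses a block $B_Q$ of $G[Z]$ and checks that it contains $Q\cap Z$.

\emph{Both vertices in $S$.} By~\eqref{eq:forest}, the numbers $\abs{Q\cap S}$ that are at least $2$ add up to at most $8k$. So the members with $\abs{Q\cap S}\le t$ contain at most $8kt$ pairs of vertices of $S$. We store the adjacency matrix of $G[S]$ in $\cO(k^2/t)$ pages of $t$ bits, and the verifier looks these pairs up by Lemma~\ref{lem:pages}. There are at most $8k/t$ other members. For each $1\le j\le8k/t$ and $v\in S$, take a switch $\sigma_{j,v}$, and impose $\neg\sigma_{j,u}\vee\neg\sigma_{j,v}$ for distinct non-adjacent $u,v\in S$. The verifier checks that $\sigma_{j,v}$ is on for all $v\in S$ in the $j$-th of these members.

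\emph{One vertex in each of $S$ and $Z$.} Apply Lemma~\ref{lem:runs} to $G[Z]$. Store the runs of each $v\in S$ in $G[Z]$ in increasing order, $t$ to a page. This takes $\cO(k^2/t)$ pages. For a block $B$ of $G[Z]$, call $(v,B)$ \emph{long} if $v$ has more than $t$ runs among the children of $B$. There are $\cO(k^2/t)$ long pairs. We hard-wire them and give each a switch $y_{v,B}$, with the free clauses $y_{v,B}\to\neg\swkept(z)$ for all $z\in B\setminus N(v)$.

Consider $Q\in\cQ$ with $Q\cap Z\ne\emptyset$, and $v\in Q\cap S$. By~\eqref{eq:forest}, there are at most $2\abs{R}=\cO(kt)$ such choices. If $\abs{Q\cap Z}\ge2$ and $(v,B_Q)$ is long, the verifier checks that $y_{v,B_Q}$ is on. This implies $Q\cap Z\subseteq N(v)$. If $Q$ is a block of the block graph $H$, then it contains the clique $B_Q\setminus X$, so the switch can indeed be turned on.

In all other cases, the runs of $v$ meeting $Q\cap Z$ lie on at most three pages. One page suffices if $\abs{Q\cap Z}=1$. Otherwise we need two for the children of $B_Q$ and one for its parent. The verifier opens these pages by Lemma~\ref{lem:pages}. By binary search in the sorted list $Q\cap Z$, it counts the vertices covered by their runs, and checks that all are covered. This takes time $\tO(t)$ for each choice of $Q$ and $v$.

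The total cost is $\tO(k^2/t+kt^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
The verifier guesses a set $X$ of at most $\ell$ vertices and checks the switches $\swkept(v)$. We store the addresses of the vertices of $F$ in $\cO(k^2/t)$ pages of $t$ addresses, and the verifier reads those of $X\cap V(F)$ by Lemma~\ref{lem:pages}. It then obtains the list of Lemma~\ref{lem:list}. This list defines $U$ and $H=G[I\cup U]$.

We claim that, once these tests are passed, the list is closed, and $G-X$ is a block graph if and only if $H$ is. If the sets of two live records meet the same component $K$ of $F-X$, then both positions lie in $T(K)$, which is a subtree of $T^X$. So both records are crowded, and both are listed. This shows that the list is closed.

It also shows that a component $K$ outside $U$ meets $N_r$ for at most one live record $r$. If there is none, then $K$ is a component of $G-X$. If there is one, then it is not listed, so it is a foot record. Then $v_r$ is the only neighbor of $K$ in $G-X$, and $N(v_r)\cap K=N_r\setminus X$ is a foot of $G[K]$. By Lemma~\ref{lem:foot}, $G[K\cup\{v_r\}]$ is a block graph. Hence $G-X$ is obtained from $H$ by adding block graphs as new components or gluing them at single vertices. This proves the claim.

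The verifier now runs Lemma~\ref{lem:feet}, guesses $\cQ$, checks (C1)--(C3), and performs the tests of Lemma~\ref{lem:inside}. If it accepts, then $H$ is a block graph by Lemma~\ref{lem:certificate}, and so $X$ is a solution. Conversely, let $X$ be a solution. The tests of Lemma~\ref{lem:list} can be passed. Since $H$ is a block graph, the remaining tests can be passed with $\cQ$ the family of its blocks meeting $I$. These settings are compatible, because different steps share only the switches $\swkept(v)$.

The list has $\cO(kt^2)$ records, so the total cost is $\tO(k^{5/3})$. The hard-wired data and the free clauses are computable in polynomial time. Theorem~\ref{thm:ram} and Lemma~\ref{lem:back} give an equivalent instance with $\tO(k^{5/3})$ vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fvs}]
Subdivide every edge of the input graph once. This preserves the minimum size of a feedback vertex set. The new graph has no triangle, so an induced subgraph of it is a block graph exactly when it is a forest. We thus have an equivalent instance of \BLOC\ with the same parameter. Construct its system as in the proof of Theorem~\ref{thm:main3}, and apply Lemma~\ref{lem:back} for \FVS.
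\end{proof}

\end{document}
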